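\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\op}{\mathrm{op}}
\newcommand{\obs}{\mathrm{obs}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\title{Exact Tensor Completion from \(O((\mu rn)^{k/2})\) Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
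Incoherent tensors can be completed at the conjectured computational threshold. For each order \(k\ge3\), we give a polynomial-time algorithm that recovers any fixed real \(n\times\cdots\times n\) tensor of multilinear rank at most \(r\) and incoherence at most \(\mu\) from \(O((\mu rn)^{k/2})\) random entries, provided \(\mu r\le n^c\) for a constant \(c=c(k)>0\). Its iterates converge geometrically to the tensor while the sample stays fixed. The sample count has no logarithmic factor and no condition number. We assume no orthogonality, genericity or joint incoherence.

Two lower bounds have the same dependence on \(\mu\), \(r\) and \(n\). Every orthogonally invariant convex program, including minimization of the tensor nuclear norm, needs \(\Omega((\mu rn)^{k/2})\) entries. Estimators of degree \(D\) need \(\Omega((\mu rn)^{k/2}D^{1-k/2})\) entries.

The algorithm repeatedly moves its error close to a space of small dimension that does not depend on the sample. A semidefinite program on pairs of entries then finds a new direction of the error. Its value concentrates so strongly that one sample serves for every error in that space.
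\end{abstract}

\section{Completion with an arbitrary core}

Let \(k\ge3\) and let \(T\) be a real array indexed by \([n]^k\). A \emph{mode-\(a\) fiber} is a vector obtained by varying the \(a\)th index and holding the others fixed. Write \(U_a\subset\R^n\) for the span of these fibers and \(P_a\) for the orthogonal projection onto \(U_a\). The tensor has \emph{multilinear rank} at most \(r\) and is \emph{\(\mu\)-incoherent} if
\[
 \dim U_a\le r,\qquad (P_a)_{ii}\le \mu r/n\qquad(a\in[k],\ i\in[n]).
\]
A sum of \(r\) rank-one tensors has multilinear rank at most \(r\). The coordinates of \(T\) in \(U_1\otimes\cdots\otimes U_k\) form its \emph{core}, about which we assume nothing. We see the entries in a mask \(\Omega\) that contains each position independently with probability \(p\).

\begin{theorem}\label{thm:main}
For each \(k\ge3\) there are constants \(C,c>0\) and a randomized algorithm with the following property. Let \(T\) be a fixed \(\mu\)-incoherent tensor of order \(k\) and multilinear rank at most \(r\), where \(1\le\mu r\le n^c\). Let \(p\in[0,1]\) satisfy
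\[
 p\ \ge\ C\Bigl(\frac{\mu r}{n}\Bigr)^{k/2}.
\]
Given \(p\), \(\mu r\) and the observed entries, the algorithm computes tensors \(T_0,T_1,\ldots\), spending time polynomial in \(n\) on each. With probability at least \(1-n^{-3}\),
\[
 \norm{T_t-T}_\infty\le 2n^k\,2^{-t}\norm T_\infty\qquad\text{for every }t\ge0 .
\]
\end{theorem}

Thus \(C(\mu rn)^{k/2}\) expected observations give every precision, and rounding recovers an integer tensor exactly. Time is counted in real arithmetic operations and spectral decompositions. The only semidefinite programs used are solved to constant accuracy.

\paragraph{Earlier work.}
For matrices, Hariri \cite{hariri} and Yan et al.\ \cite{yan} proved that \(O(\mu rn\log n)\) entries suffice, and the logarithm is necessary. Their theorem can be applied to the most nearly square unfolding of a tensor, as in \cite{square}. This takes order \((\mu rn)^{k/2}\log n\) entries for even \(k\). For odd \(k\) it takes more than \(n^{(k+1)/2}\).

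Barak and Moitra \cite{bm} and Montanari and Sun \cite{ms} obtained approximate completion with the exponent \(k/2\). For \(k=3\), exact completion with this exponent was proved for orthogonal components by Jain and Oh \cite{jo} and Potechin and Steurer \cite{ps}, for random components by Kivva and Potechin \cite{kp}, and for robustly independent components by Liu and Moitra \cite{lm}. The bounds in \cite{ps,kp} are linear in \(r\) up to logarithms, under hypotheses stronger than ours. General cores were treated by Xia and Yuan \cite{xy} and Tong et al.\ \cite{tong}. Their bounds contain a higher power of \(r\) than Theorem~\ref{thm:main}, a power of the condition number of the unfoldings, and several logarithms. Yuan and Zhang \cite{yz} analyzed the tensor nuclear norm, which is NP-hard to compute. The closest result without logarithms that we know is due to Stephan and Zhu \cite{sz}. At bounded rank they find, from \(O(n^{k/2})\) entries, vectors correlated with the sufficiently strong components.

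The exponent \(k/2\) is conjectured to be optimal for polynomial-time algorithms. The evidence comes from random constraint satisfaction \cite{bm,fpv,kmow}. Indeed, if the indices carry a balanced labeling by \(r\) symbols, then any function of the \(k\) labels is a tensor of multilinear rank at most \(r\) with \(\mu=1\). Appendix~\ref{app:lower} gives lower bounds in all three parameters for invariant convex programs and for low-degree estimators. We do not prove hardness for all polynomial-time algorithms. We also leave open the range \(\mu r>n^c\), and our constant \(c\) is small.

The difficulty is that a weak component of \(T\) becomes visible only after the stronger ones have been subtracted. Each search for a new component needs order \((\mu rn)^{k/2}\) entries, so we cannot afford a new sample for each search. On a reused sample, the error being searched depends on the mask. We overcome this by moving the error close to \(U_1\otimes\cdots\otimes U_k\) before each search. The algorithm does not know that space, but the space is fixed and has dimension at most \(r^k\). We design a search that fails with probability \(O(e^{-\sqrt n})\) on a fixed tensor, and take a union bound over the space. All other steps need polynomially fewer entries and can use independent batches.

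Several ingredients are borrowed. Estimating a Gram matrix from pairs of entries on a common fiber underlies \cite{ms,xy,sz}, and such pairs are called wedges in \cite{wedge}. Our penalty is a form of the Bethe Hessian \cite{skz}. Fan and Montanari \cite{fm} used the Ihara--Bass formula to bound semidefinite programs on sparse graphs, and the insensitivity of such programs to single edges is used in \cite{msen}. Refining a matrix estimate one scale at a time appears in \cite{hw,kllst,cly}. The one substantial result that we quote is a spectral radius bound of Benaych-Georges, Bordenave and Knowles \cite{bbk}.

Section~\ref{sec:reduction} builds the algorithm from a search procedure, and Section~\ref{sec:search} constructs that procedure. Appendix~\ref{app:nb} proves the matrix inequality it uses. Appendix~\ref{app:batch} treats the small batches, and Appendix~\ref{app:gap} shows how to gain precision without new entries. Appendix~\ref{app:lower} contains the lower bounds.

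\section{Reduction to the search for one direction}\label{sec:reduction}

Put \(\nu=\mu r\). Call \(\cU=U_1\otimes\cdots\otimes U_k\) the \emph{core space}. It contains \(T\), and its orthogonal projection is \(P=P_1\cdots P_k\). An operator with subscript \(a\) acts on mode \(a\), so operators with different subscripts commute.

Inner products of arrays are averages over their indices. Thus \(\norm F_2^2=\avg_eF(e)^2\). A kernel \(J\) acts by \((Jv)(i)=\avg_\alpha J(i,\alpha)v(\alpha)\), and so \(\norm{Jv}_\infty\le\norm J_\infty\norm v_2\). The \emph{unfolding} \(F_{(a)}\) is the operator with kernel \(F(i,\alpha)\), where \(i\) is the index in mode \(a\) and \(\alpha\) lists the other indices. Its Hilbert--Schmidt norm is \(\norm F_2\). Write \(F[x]=F_{(1)}^*x\) for the contraction of \(F\) with \(x\) in mode one.

Evaluation at \(i\) on \(U_a\) is the inner product with the \(i\)th column of \(nP_a\), whose squared norm is \(n(P_a)_{ii}\le\nu\). Taking traces and tensor products gives
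\begin{equation}\label{eq:flat}
 \dim U_a\le\nu,\qquad
 \norm F_\infty\le\nu^{j/2}\norm F_2
 \quad\text{for \(F\) in a product of \(j\) of the spaces }U_a .
\end{equation}

\paragraph{Negligible errors.}
Set \(L=n^c\), so that \(\nu\le L\). The exponent in \(L^{O(1)}\) always depends on \(k\) alone, and never on \(c\). A quantity is \emph{negligible} if it is at most \(L^{O(1)}n^{-1/8}\). We write \(F\approx F'\) when \(\norm{F-F'}_\infty\) is negligible. Only finitely many such exponents occur. After fixing them, we take \(c\) small enough that every count \(L^{O(1)}\) is \(o(n^{1/8})\), and every negligible quantity is of smaller order than the thresholds \(L^{-O(1)}\) with which it is compared. We then assume \(n\ge n_0(k)\), so that \(L\) exceeds any needed constant multiple of \(\log^2n\). Taking \(C>n_0^{k/2}\) makes the hypothesis of Theorem~\ref{thm:main} void for smaller \(n\).

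\paragraph{The masks.}
Let \(K\) be the constant in Theorem~\ref{thm:search}, and put
\[
 p_0=K(\nu/n)^{k/2},\qquad p_1=n^{-k/2-1/8}.
\]
We use a mask \(\Omega_0\) of rate \(p_0\), a mask \(\Omega_*\) of rate \(p_1\), and \(\lfloor n^{1/8}\rfloor\) further masks of rate \(p_1\), called \emph{batches}. All are independent. Their union has rate at most \(p\) when \(C\ge K+2\). They can therefore be coupled with \(\Omega\), position by position, so as to lie inside it. The algorithm draws them from their conditional law given \(\Omega\).

The masks \(\Omega_0\) and \(\Omega_*\) are reused throughout, while each batch is read once. An array is \emph{available} if it is independent of the unread batches and the algorithm can evaluate it at observed positions. The error of any tensor computed so far is available.

\begin{theorem}[One search for the whole core space]\label{thm:search}
There are an absolute constant \(K\) and a polynomial-time procedure \textsc{Search} that reads an array \(F\) on \(\Omega_0\) and returns at most \(20\nu\) vectors \(x\) with \(\norm x_2=1\) and \(\norm x_\infty\le5\nu\). With probability at least \(1-n^{-10}\), the following holds for all \(R\in\cU\) and all \(F\) simultaneously. If
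\[
 \tfrac12\le\norm{R_{(1)}}_\op\le1,\qquad \norm{F-R}_\infty\le L^{-2k},
\]
then one of the returned vectors satisfies \(\norm{R[x]}_2\ge1/5\).
\end{theorem}

\begin{lemma}[Estimates from batches]\label{lem:batch}
Let \(F\) be an available array with \(\norm F_\infty\le L^{O(1)}\). Using \(O(\log^2n)\) batches, either of the following can be estimated with negligible error in every entry, except with probability \(n^{-10}\).
\begin{enumerate}
\item[(a)] The vector \(i\mapsto\avg_\alpha F(i,\alpha)\) of slice means in any mode.
\item[(b)] The kernel of \((\bar F_{(a)}\bar F_{(a)}^*)^2\), where \(a\ge2\) and \(\bar F\) is the average of \(F\) over its first index.
\end{enumerate}
\end{lemma}

The proofs are in Section~\ref{sec:search} and Appendix~\ref{app:batch}. In the next two lemmas we assume that the event of Theorem~\ref{thm:search} holds and that every call to Lemma~\ref{lem:batch} succeeds. Both procedures run in polynomial time.

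\subsection{Returning to the core space}

The first lemma lets the error grow by a power of \(L\). In exchange, the part of the error outside \(\cU\) becomes negligible.

\begin{lemma}\label{lem:return}
Given \(\widehat T\) with \(\norm{T-\widehat T}_\infty\le1\), one can use \(L^{O(1)}\) batches to compute \(\widetilde T\) with
\[
 \norm{T-\widetilde T}_2\le L^{O(1)},\qquad \widetilde T\approx P\widetilde T .
\]
\end{lemma}
\begin{proof}
Fix a mode \(a\). Put \(M=T_{(a)}\), \(\widehat M=\widehat T_{(a)}\) and \(E=M-\widehat M\), so that \(\norm E_\op\le1\). Let \((\sigma_l,u_l,v_l)\) be the singular triples of \(\widehat M\) with \(\sigma_l>2\). There are at most \(\nu\) of them, since \(M\) has rank at most \(\nu\). We have
\[
 \sigma_lu_l=Mv_l-Ev_l,\qquad Mv_l\in U_a,\qquad
 \norm{Mv_l}_2\le\sigma_l+1,\qquad\norm{Ev_l}_\infty\le1 .
\]
Hence \(\norm{u_l}_\infty\le2\sqrt\nu\) by \eqref{eq:flat}. The same argument for the adjoints gives \(\norm{v_l}_\infty\le2\nu^{(k-1)/2}\).

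The vector \(Ev_l\) consists of the slice means of the available array \(E(i,\alpha)v_l(\alpha)\). Lemma~\ref{lem:batch}(a) gives \(h_l\approx Ev_l\). Define
\[
 Q_a=\sum_l(u_l+h_l/\sigma_l)u_l^*,\qquad V=\sum_lv_lv_l^* .
\]
The kernel of \(Q_a\) is bounded by \(L^{O(1)}\), and
\[
 Q_a\widehat M=\sum_l(\sigma_lu_l+h_l)v_l^*\approx MV .
\]
The range of \(MV\) lies in \(U_a\), so \((I-P_a)Q_a\widehat T\approx0\). Also \(M-MV\) has rank at most \(\nu\) and operator norm at most \(\norm{\widehat M(I-V)}_\op+1\le3\). Therefore \(\norm{Q_a\widehat T-\widehat T}_2\le3\sqrt\nu+2\).

Construct every \(Q_a\) from the same \(\widehat T\), and set \(\widetilde T=Q_1\cdots Q_k\widehat T\). The identity
\[
 \widetilde T-\widehat T=\sum_aQ_1\cdots Q_{a-1}(Q_a\widehat T-\widehat T)
\]
gives the first claim. Each \(Q_a\) and \(P_a\) multiplies supremum norms by at most \(L^{O(1)}\). Commuting the modes gives \((I-P_a)\widetilde T\approx0\) for every \(a\). The second claim follows from \(I-P=\sum_aP_1\cdots P_{a-1}(I-P_a)\).
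\end{proof}

\subsection{Learning an error in the core space}

\begin{lemma}\label{lem:learn}
Fix \(A\ge1\), depending only on \(k\). Let \(H\) be available, with \(H\approx H_0\) for some \(H_0\in\cU\) satisfying \(\norm{H_0}_2\le1\). Using \(\Omega_0\) and \(L^{O(1)}\) batches, one can compute \(S\) with \(\norm{H-S}_\infty\le L^{-A}\).
\end{lemma}
\begin{proof}
Put
\[
 \tau=L^{-A-k},\qquad\gamma=\tau L^{-2},\qquad\zeta=(\gamma L^{-3})^4 .
\]
We keep a list \(X\) of vectors returned by \textsc{Search}, initially empty, and run at most \(\lfloor L^2\rfloor\) rounds. A round adds \(O(\nu\log n)\) vectors, so \(|X|\le L^4\) throughout. Each round fits the original array \(H\) anew, so estimation errors do not accumulate.

\emph{Fit.} For \(x\in X\) and \(a\ge2\), define
\[
 G_{a,x}=H_0[x]_{(a)}H_0[x]_{(a)}^*,\qquad\Gamma_a=\sum_{x\in X}G_{a,x}^2 .
\]
These operators are positive semidefinite with range in \(U_a\). Apply Lemma~\ref{lem:batch}(b) to the arrays \(x(e_1)H(e)\), add the estimates, and symmetrize. This gives kernels \(\widehat\Gamma_a\approx\Gamma_a\). Here replacing \(H\) by \(H_0\) has a negligible effect, because all factors are bounded by \(L^{O(1)}\).

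Let \(\Pi_a\) be the spectral projection of \(\widehat\Gamma_a\) for eigenvalues above \(\zeta\). Its rank is at most \(\nu\), since \(\Gamma_a\) has rank at most \(\nu\). A unit eigenvector \(w\) with eigenvalue \(\lambda>\zeta\) satisfies \(w\approx\lambda^{-1}\Gamma_aw\in U_a\). In particular \(\norm w_\infty\le2\sqrt\nu\). With \(\Pi=\Pi_2\cdots\Pi_k\),
\[
 \Pi H_0=\sum_{w}\bigl((H_0)_{(1)}w\bigr)\otimes w ,
\]
where now \(w\) runs over the at most \(\nu^{k-1}\) products of orthonormal eigenvectors in modes \(2,\ldots,k\). The first factors lie in \(U_1\), so \(\Pi H_0\approx P\Pi H_0\). Estimate these factors by Lemma~\ref{lem:batch}(a) to obtain \(S\approx\Pi H_0\). With \(R=P(H-S)\in\cU\), we get
\begin{equation}\label{eq:residual}
 H-S\ \approx\ R\ \approx\ (I-\Pi)H_0,\qquad\norm R_2\le2 .
\end{equation}

The listed vectors barely see \(R\). Indeed \(G_{a,x}^2\preceq\Gamma_a\) and \((I-\Pi_a)\Gamma_a(I-\Pi_a)\preceq2\zeta I\), so \(\norm{(I-\Pi_a)G_{a,x}}_\op\le\sqrt{2\zeta}\). Since \(I-\Pi\preceq\sum_{a\ge2}(I-\Pi_a)\),
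\[
 \norm{(I-\Pi)H_0[x]}_2^2\le\sum_{a\ge2}\tr\bigl((I-\Pi_a)G_{a,x}\bigr)\le k\nu\sqrt{2\zeta}.
\]
By \eqref{eq:residual} and the choice of \(\zeta\),
\begin{equation}\label{eq:old}
 \norm{R[x]}_2\le\gamma L^{-2}\qquad(x\in X).
\end{equation}

\emph{Test.} Estimate \(\norm{H-S}_2^2\) by Lemma~\ref{lem:batch}(a). If the estimate is at most \(\tau^2\), return \(S\). In that case \(\norm R_2\le2\tau\), and \eqref{eq:flat} and \eqref{eq:residual} give \(\norm{H-S}_\infty\le3L^{k/2}\tau\le L^{-A}\).

\emph{Search.} Otherwise \(\norm R_2\ge\tau/2\). As \(R_{(1)}\) has rank at most \(\nu\), its operator norm lies in \([\tau/L,2]\). Run \textsc{Search} on \((H-S)/s\) for every power of two \(s\in[\tau/L,4]\), and add all outputs to \(X\). For one of these values, \(R/s\) meets the hypotheses of Theorem~\ref{thm:search}. Thus some new vector satisfies
\begin{equation}\label{eq:new}
 \norm{R[x]}_2\ge s/5\ge\gamma .
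\end{equation}

\emph{Number of rounds.} We use the determinant potential familiar from linear bandits \cite{dhk}. Suppose that all \(t_0=\lfloor L^2\rfloor\) rounds reach the search. Let \(R_t\) and \(x_t\) be the tensor and vector in \eqref{eq:new} at round \(t\). Put
\[
 y_t=P_1x_t,\qquad u_t=(R_t)_{(1)}\frac{R_t[x_t]}{\norm{R_t[x_t]}_2}\in U_1 .
\]
Then \(\norm{u_t}_2\le2\) and \(\langle u_t,y_t\rangle\ge\gamma\), while \eqref{eq:old} gives \(|\langle u_t,y_j\rangle|\le\gamma L^{-2}\) for \(j<t\). On \(U_1\) define \(\Sigma_t=(\gamma^2/8)I+\sum_{j<t}y_jy_j^*\). We have
\[
 \langle u_t,\Sigma_tu_t\rangle\le\gamma^2/2+\gamma^2L^{-2}\le\gamma^2 .
\]
Cauchy--Schwarz now gives \(\langle y_t,\Sigma_t^{-1}y_t\rangle\ge1\), so \(\det\Sigma_{t+1}\ge2\det\Sigma_t\). Since \(\norm{y_t}_2\le1\),
\[
 2^{t_0}\le(1+8t_0/\gamma^2)^{\nu}\le\exp\bigl(O(L\log L)\bigr).
\]
This is false for large \(n\). Some round therefore returns \(S\). Each round uses \(L^{O(1)}\) batches.
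\end{proof}

\subsection{Reaching every precision}

The two lemmas will halve the error, but they consume batches. At most scales no new batch is needed. Put
\[
 \Lambda=n^{10k},\qquad\norm F_\obs^2=\frac1{p_1n^k}\sum_{e\in\Omega_*}F(e)^2 .
\]
For every array,
\begin{equation}\label{eq:crude}
 \norm F_\obs\le n^{k/2}\norm F_2,\qquad\norm F_\infty\le n^{k/2}\norm F_2 .
\end{equation}

\begin{lemma}[Crossing a spectral gap]\label{lem:gap}
There is an event for \(\Omega_*\), of probability at least \(1-n^{-10}\), on which \(\norm T_2\le2\norm T_\obs\) and the following holds. Given any \(\theta>0\) and any \(\widehat T\) with \(\norm{T-\widehat T}_\infty\le\theta\), a polynomial-time procedure reading only \(\Omega_*\) either declines or returns \(T'\) with \(\norm{T-T'}_\infty\le\theta/2\). It declines only if some unfolding \(T_{(a)}\) has a singular value in \((\theta/\Lambda,2\Lambda\theta)\).
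\end{lemma}

The procedure is one least-squares fit, described in Appendix~\ref{app:gap}.

\begin{proof}[Proof of Theorem~\ref{thm:main} from the results above]
Work on the events of Theorem~\ref{thm:search} and Lemma~\ref{lem:gap}. Put \(T_0=0\), \(\theta_0=2n^{k/2}\norm T_\obs\) and \(\theta_t=2^{-t}\theta_0\). By \eqref{eq:crude} and Lemma~\ref{lem:gap},
\[
 \norm T_\infty\le\theta_0\le2n^k\norm T_\infty .
\]
If \(\theta_0=0\) we are done. Otherwise we maintain \(\norm{T-T_t}_\infty\le\theta_t\).

At step \(t\), first try the procedure of Lemma~\ref{lem:gap}. If it returns a tensor, that tensor is \(T_{t+1}\). If it declines, rescale so that \(\theta_t=1\) and apply Lemma~\ref{lem:return} to \(T_t\). This gives \(\norm{T-\widetilde T}_2\le L^{A_1}\), where \(A_1\) depends only on \(k\). The array \(H=L^{-A_1}(T-\widetilde T)\) satisfies the hypothesis of Lemma~\ref{lem:learn} with \(H_0=PH\). Apply that lemma with \(A=A_1+1\), and put \(T_{t+1}=\widetilde T+L^{A_1}S\). Its error is at most \(1/L\le1/2\), as required.

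The unfoldings of \(T\) have at most \(k\nu\) nonzero singular values in all. Each lies in \((\theta_t/\Lambda,2\Lambda\theta_t)\) for \(O(\log n)\) values of \(t\). The procedure of Lemma~\ref{lem:gap} therefore declines at most \(L^2\) times in the entire run. So the run uses \(L^{O(1)}\le\lfloor n^{1/8}\rfloor\) batches. Conditionally on the past, each call to Lemma~\ref{lem:batch} fails with probability at most \(n^{-10}\). The total failure probability is at most \((2+n^{1/8})n^{-10}\le n^{-3}\).
\end{proof}

\section{Finding a direction from pairs of entries}\label{sec:search}

In this section \(n\times n\) matrices have their usual products and trace inner product. A \emph{wedge} is a pair \((\{i,j\},\alpha)\), with \(i\ne j\) and \(\alpha\in[n]^{k-1}\), such that \(\Omega_0\) meets the fiber \([n]\times\{\alpha\}\) in exactly \((i,\alpha)\) and \((j,\alpha)\). Each possible wedge occurs with probability \(\pi=p_0^2(1-p_0)^{n-2}\). Put
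\[
 d=n^k\pi,\qquad\eps^2=\nu^k/d .
\]
Since \(np_0=o(1)\), we have \(K^2\nu^k/2\le d\le K^2\nu^k\). Thus \(\eps^2\le2/K^2\), and the expected number of wedges is at most \(nd/2\).

For an array \(F\), give a wedge the weight \(w=F(i,\alpha)F(j,\alpha)/d\). Consider the linear function and the convex set
\begin{equation}\label{eq:sdp}
 \begin{aligned}
 f_F(Z)&=\sum_{\text{wedges}}\bigl[2wZ_{ij}-80w^2(Z_{ii}+Z_{jj})\bigr],\\
 \cZ&=\{Z\succeq0:\ \tr Z\le1,\ Z_{ii}\le\nu/n\text{ for all }i\}.
 \end{aligned}
\end{equation}
The procedure \textsc{Search} finds \(Z\in\cZ\) that maximizes \(f_F\) to within \(1/100\). It takes a Euclidean orthonormal eigenbasis of \(Z\) and returns \(x=\sqrt n\,z\) for each basis vector \(z\) with eigenvalue above \(1/(20\nu)\). There are at most \(20\nu\) of these, and \(z_i^2\le20\nu Z_{ii}\le20\nu^2/n\). Hence \(\norm x_2=1\) and \(\norm x_\infty\le5\nu\).

The quadratic penalty in \eqref{eq:sdp} cancels the effect of indices that meet unusually many heavy wedges. This removes the logarithm. The bound on the diagonal limits the influence of each wedge, which makes the union bound possible.

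\subsection{The signal and its variance}

Fix \(R\in\cU\) with \(1/2\le\norm{R_{(1)}}_\op\le1\). The operator \(R_{(1)}R_{(1)}^*\) has the matrix
\[
 G_{ij}=\frac1n\avg_\alpha R(i,\alpha)R(j,\alpha).
\]
A slice \(R(i,\cdot)\) is the image under \(R_{(1)}^*\) of the vector representing evaluation at \(i\) on \(U_1\). A fiber \(R(\cdot,\alpha)\) is the image under \(R_{(1)}\) of a product of \(k-1\) such vectors. Consequently
\begin{equation}\label{eq:three}
 \avg_\alpha R(i,\alpha)^2\le\nu,\qquad
 \avg_jR(j,\alpha)^2\le\nu^{k-1},\qquad R(i,\alpha)^2\le\nu^k .
\end{equation}
In particular \(|G_{ij}|\le\nu/n\) and \(\tr G\le\nu\).

Take \(F=R\). The weights on a pair \(\{i,j\}\) have expected sum \(G_{ij}\). By \eqref{eq:three}, every weight satisfies \(|w|\le\eps^2\), and
\begin{equation}\label{eq:variance}
 \begin{aligned}
 \E\sum_{\text{wedges on }\{i,j\}}w^2
  &=\frac1{nd}\avg_\alpha R(i,\alpha)^2R(j,\alpha)^2\le\frac{\eps^2\nu}{n},\\
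 \E\sum_{\text{wedges at }i}w^2
  &\le\frac1d\avg_\alpha\Bigl[R(i,\alpha)^2\avg_jR(j,\alpha)^2\Bigr]\le\eps^2 .
 \end{aligned}
\end{equation}
These bounds determine the sampling rate. They are small when \(d\) is a large multiple of \(\nu^k\), that is, when \(p_0\) is a large multiple of \((\nu/n)^{k/2}\). Appendix~\ref{app:nb} turns bounds of this form into a matrix inequality.

\begin{lemma}\label{lem:bethe}
There is an absolute constant \(\eps_0>0\) with the following property. Let \(0<\eps\le\eps_0\) and \(1\le\nu\le\sqrt n\). Let \(N\) be symmetric, with zero diagonal and independent centered entries above the diagonal. Suppose that
\[
 |N_{ij}|\le2\eps^2,\qquad\E N_{ij}^2\le\eps^2\nu/n,\qquad\sum_j\E N_{ij}^2\le\eps^2 .
\]
For large \(n\), with probability at least \(1-n^{-3}\),
\[
 N\preceq\tfrac1{20}I+40\diag\Bigl(\sum_jN_{ij}^2\Bigr)_{i\in[n]} .
\]
\end{lemma}

Fix \(K\) so large that \(\eps\le\eps_0\) and \(80\eps^2\le1/100\).

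\subsection{The value for a fixed tensor}

Let \(u\in U_1\) be a top eigenvector of \(G\) of Euclidean norm one. Incoherence gives \(uu^{\mathsf T}\in\cZ\). Define
\[
 \Phi=\max_{Z\in\cZ}\bigl[f_R(Z)-\langle G,Z\rangle\bigr],\qquad\Psi=f_R(uu^{\mathsf T}).
\]

\begin{lemma}\label{lem:fixed}
With probability at least \(1-4e^{-\sqrt n}\), we have \(\Phi\le0.06\) and \(\Psi\ge0.23\).
\end{lemma}
\begin{proof}
Both quantities are defined for any multiset of wedges. Every \(Z\in\cZ\) has \(|Z_{ij}|\le\nu/n\). Adding or deleting one wedge therefore changes either quantity by at most \((2\eps^2+160\eps^4)\nu/n\le\nu/n\).

\emph{Expectations.} Since \(\norm G_\op\ge1/4\), the second line of \eqref{eq:variance} gives
\[
 \E\Psi\ge\tfrac14-\nu/n-80\eps^2\ge0.24-o(1).
\]

To bound \(\E\Phi\), consider first the \emph{pair model}. In it each pair \(\{i,j\}\) independently receives one wedge with probability \(d/n\), with \(\alpha\) uniform, and otherwise receives none. Each possible wedge again has probability \(\pi\), so \eqref{eq:variance} still holds. Let \(W\) be the symmetric matrix of weights, with zeros elsewhere. Lemma~\ref{lem:bethe} applies to \(N=W-\E W\). Moreover \(\E W\) is \(G\) with its diagonal deleted, so \(\E W\preceq G\) and \(N_{ij}^2\le2W_{ij}^2+2\nu^2/n^2\). On the event of that lemma,
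\[
 W-80\diag\Bigl(\sum_jW_{ij}^2\Bigr)-G\preceq\Bigl(\frac1{20}+\frac{80\nu^2}{n}\Bigr)I .
\]
The left side is the matrix of the linear function maximized in \(\Phi\). Off that event we use \(\Phi\le n\nu\). Hence \(\E\Phi\le0.05+o(1)\) in the pair model.

We compare both models with the one in which all wedges have independent Poisson multiplicities of mean \(\pi\). A Bernoulli variable and a Poisson variable with the same mean \(m\le1\) can be coupled with expected absolute difference \(2(e^{-m}-1+m)\le m^2\). Apply this coupling within each pair for the pair model, and within each fiber for the actual wedges. In each group use one sequence of independent uniform locations for both counts. A fiber contains a wedge with probability \(\pi_1=\binom n2\pi\le d/(2n^{k-2})\). The expected numbers of changed wedges in the two comparisons add up to at most
\[
 \binom n2(d/n)^2+n^{k-1}\pi_1^2\le d^2,
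\]
where we used \(k\ge3\). So \(\E\Phi\) changes by at most \(d^2\nu/n=o(1)\), and \(\E\Phi\le0.05+o(1)\) for the actual wedges too.

\emph{Concentration.} Reveal the independent fibers one at a time. For the Doob martingale of \(\Phi\) or \(\Psi\), each increment is at most \(2\nu/n\) in absolute value. Its conditional variance is at most \(\pi_1\nu^2/n^2\), by comparison with the outcome in which the fiber has no wedge. These variances sum to at most \(d\nu^2/n\). For increments bounded by \(b\) and total conditional variance at most \(v\), Freedman's inequality \cite{freedman} bounds the probability of a deviation of size \(t\) by \(2\exp(-t^2/(2v+2bt))\). With \(t=1/200\), this is at most \(2\exp(-n/L^{O(1)})\le2e^{-\sqrt n}\).
\end{proof}

\subsection{Passing to every tensor in the core space}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
The admissible tensors \(R\) lie in a space of dimension at most \(L^k\), and they have \(\norm R_\infty\le L^{k/2}\) by \eqref{eq:three}. A volume comparison gives an \(L^{-2k}\)-net of admissible tensors, in the supremum norm, with at most \((3L^{3k})^{L^k}\le\exp(n^{1/8})\) points. The net does not depend on \(\Omega_0\). With probability at least \(1-n^{-10}\), the conclusion of Lemma~\ref{lem:fixed} holds at every net point and there are at most \(nd\) wedges. The last assertion follows from the Chernoff bound.

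Let \(R\) and \(F\) satisfy the hypotheses. Choose a net point \(R'\) within \(L^{-2k}\) of \(R\), and let \(G'\) be its matrix. Then \(\norm{G-G'}_\op=o(1)\). Replacing \(R'\) by \(F\) changes each weight, and each squared weight, by \(O(L^{k/2-2k}/d)\). Summing over the wedges gives
\[
 \max_{Z\in\cZ}|f_F(Z)-f_{R'}(Z)|=O\bigl(L^{1+k/2-2k}\bigr)=o(1).
\]
The matrix \(Z\) found by \textsc{Search} therefore satisfies
\[
 \langle G,Z\rangle\ge f_F(Z)-0.06-o(1)\ge0.23-0.01-0.06-o(1)\ge\tfrac1{10}.
\]
The eigenvalues of \(Z\) that are at most \(1/(20\nu)\) contribute at most \(\tr G/(20\nu)\le1/20\) to this pairing. The other eigenvalues sum to at most one. Some retained eigenvector \(z\) thus has \(z^{\mathsf T}Gz\ge1/20\). For \(x=\sqrt n\,z\), this says \(\norm{R[x]}_2^2\ge1/20>1/25\).
\end{proof}

\appendix

\section{A matrix inequality from nonbacktracking walks}\label{app:nb}

For a symmetric matrix \(N\) with zero diagonal, the nonbacktracking operator \(B_N\) acts on vectors indexed by \([n]^2\) through
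\[
 (B_Nv)_{ij}=\sum_{l\ne i}N_{jl}v_{jl}.
\]
We use the case \(q=1\) of \cite[Thm.~2.5]{bbk}. Suppose that the entries of such a matrix \(Y\) above the diagonal are independent and centered, and that
\[
 |Y_{ij}|\le1,\qquad\sum_j\E Y_{ij}^2\le1,\qquad\E Y_{ij}^2\le\nu/n,\qquad1\le\nu\le\sqrt n .
\]
Then, for absolute constants \(C_1,c_1>0\), the spectral radius \(\rho\) obeys
\begin{equation}\label{eq:bbk}
 \Prob\{\rho(B_Y)\ge t\}\le C_1n^{3-c_1\log t}\qquad(t\ge1).
\end{equation}
The deduction below is the weighted Ihara--Bass argument, as in \cite{bbk,fm}.

\begin{proof}[Proof of Lemma~\ref{lem:bethe}]
Apply \eqref{eq:bbk} to \(Y=N/\eps\) with a large absolute constant \(t\). For small enough \(\eps_0\), we get \(|N_{ij}|\le1/40\) always and \(\rho(B_N)<1/20\) with probability at least \(1-n^{-3}\). Assume both bounds. For \(\lambda\ge1/20\), define a symmetric matrix and a diagonal matrix by
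\[
 N(\lambda)_{ij}=\frac{\lambda N_{ij}}{\lambda^2-N_{ij}^2},\qquad
 M(\lambda)_{ii}=1+\sum_j\frac{N_{ij}^2}{\lambda^2-N_{ij}^2}.
\]
Suppose that \(M(\lambda)y=N(\lambda)y\) with \(y\ne0\). Put \(v_{ij}=(\lambda y_j-N_{ij}y_i)/(\lambda^2-N_{ij}^2)\). Substitution gives
\[
 \sum_lN_{jl}v_{jl}=y_j,\qquad\lambda v_{ij}+N_{ij}v_{ji}=y_j .
\]
The first identity shows that \(v\ne0\). Together they give \(B_Nv=\lambda v\), a contradiction. So \(M(\lambda)-N(\lambda)\) is nonsingular for all \(\lambda\ge1/20\). It tends to \(I\) as \(\lambda\to\infty\), and is therefore positive definite throughout.

The entries of \(N-\lambda N(\lambda)\) have absolute values \(|N_{ij}|^3/(\lambda^2-N_{ij}^2)\). A symmetric matrix is bounded above by the diagonal matrix of its absolute row sums. Hence
\[
 N\preceq\lambda M(\lambda)+\diag\Bigl(\sum_j\frac{|N_{ij}|^3}{\lambda^2-N_{ij}^2}\Bigr)
  =\lambda I+\diag\Bigl(\sum_j\frac{N_{ij}^2}{\lambda-|N_{ij}|}\Bigr).
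\]
Take \(\lambda=1/20\) and use \(|N_{ij}|\le1/40\).
\end{proof}

\section{Variances of the batch estimates}\label{app:batch}

\begin{proof}[Proof of Lemma~\ref{lem:batch}]
Condition on the masks read so far, and rescale so that \(\norm F_\infty\le1\). For each required entry we give an unbiased estimator that uses at most four batches and has variance at most \(15n^{-3/8}\). By Chebyshev's inequality, its error exceeds \(n^{-1/8}\) with probability at most \(1/4\). The median of \(\lceil\log^2n\rceil\) independent copies has such an error with probability at most \(\exp(-\tfrac18\log^2n)\), by Hoeffding's inequality. The same batches serve all entries, and a union bound over at most \(n^2\) entries finishes the proof.

For (a), sum the sampled entries of the slice and divide by \(p_1n^{k-1}\). The variance is at most \(1/(p_1n^{k-1})\le n^{-3/8}\).

For (b), write a position as \((i,j,\beta)\), where \(i\) is in mode one, \(j\) is in mode \(a\), and \(\beta\) takes \(m=n^{k-2}\ge n\) values. From four batches \(\Omega^1,\ldots,\Omega^4\) form
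\[
 Y^t(j,\beta)=\frac1{np_1}\sum_{i:\,(i,j,\beta)\in\Omega^t}F(i,j,\beta).
\]
All these variables are independent. They have means \(\bar F(j,\beta)\) and variances at most \(v=1/(np_1)=m^{1/2}n^{1/8}\). An unbiased estimator of the kernel at \((j,j')\) is
\[
 \avg_{\beta,l,\beta'}Y^1(j,\beta)\,Y^2(l,\beta)\,Y^3(l,\beta')\,Y^4(j',\beta').
\]
Split each factor into its mean and its centered part. The error is a sum of fifteen orthogonal terms, indexed by the nonempty set \(I\subset\{1,2,3,4\}\) of centered factors. In the second moment of one term, two triples \((\beta,l,\beta')\) contribute only if they agree on every index that occurs in a centered factor. Their contribution is then at most \(v^{|I|}\) in absolute value.

Group the factors as \(\{1,2\}\), which share \(\beta\), and \(\{3,4\}\), which share \(\beta'\). A group with one centered factor costs \(v/m\le n^{-3/8}\). A group with two costs \(v^2/m=n^{1/4}\) and forces agreement on \(l\), which has probability \(1/n\). If neither group has two centered factors, the second moment is at most \(n^{-3/8}\). Otherwise it is at most \((n^{1/4})^2/n=n^{-1/2}\).
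\end{proof}

\section{Least squares across a spectral gap}\label{app:gap}

For a projection \(Q\) write \(Q^\perp=I-Q\). Define
\[
 \cV=\{F:\ P_a^\perp P_b^\perp F=0\text{ for all }a\ne b\}.
\]
This space contains \(\cU\). The projections \(P_a\) commute, and their joint eigenspaces show that
\begin{equation}\label{eq:tangent}
 \dist_2(F,\cV)\le\sum_{a<b}\norm{P_a^\perp P_b^\perp F}_2,\qquad
 P_\cV\preceq\sum_a\prod_{b\ne a}P_b .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
By \eqref{eq:tangent}, the diagonal entries of the matrix \(P_\cV\) are at most \(k(\nu/n)^{k-1}\). On \(\cV\), the form \(\norm\cdot_\obs^2\) is thus a sum of independent positive semidefinite operators, with total mean \(I\) and with norms at most
\[
 \varrho=k(\nu/n)^{k-1}/p_1\le kL^kn^{-3/8}.
\]
The matrix Chernoff inequality \cite[Cor.~5.2]{tropp} says that the least eigenvalue of such a sum is below \(1/2\) with probability at most \(\dim(\cV)e^{-1/(8\varrho)}\le n^{-10}\). Our event is that
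\begin{equation}\label{eq:injective}
 \norm F_2\le2\norm F_\obs\qquad(F\in\cV).
\end{equation}

\emph{The procedure.} Rescale so that \(\theta=1\). Decline if some \(\widehat T_{(a)}\) has a singular value in \((2,\Lambda)\). Otherwise let \(\widehat P_a\) project onto its left singular vectors with singular values at least \(\Lambda\). Define \(\widehat\cV\) from these projections in the same way as \(\cV\). Let \(T'\) minimize \(\norm{T'-T}_\obs\) over \(\widehat\cV\). Return \(T'\) if the minimum is at most \(\Lambda^{-1/2}\), and decline otherwise.

Suppose that the first test is passed. We have \(\norm{(T-\widehat T)_{(a)}}_\op\le1\) and \(P_a^\perp T=0\). It follows that
\begin{equation}\label{eq:angles}
 \norm{P_a^\perp\widehat P_a}_\op\le1/\Lambda,\qquad
 \norm{\widehat P_a^\perp T_{(a)}}_\op\le3,\qquad
 \norm{\widehat P_a^\perp T}_2\le3\sqrt\nu .
\end{equation}

\emph{A returned tensor is accurate.} Put \(h=\norm{T'-T}_2\). For \(a\ne b\), membership in \(\widehat\cV\) gives \(T'=\widehat P_aT'+\widehat P_b\widehat P_a^\perp T'\). Hence
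\[
 P_a^\perp P_b^\perp T'
 =(P_a^\perp\widehat P_a)P_b^\perp(T'-T)+(P_b^\perp\widehat P_b)P_a^\perp\widehat P_a^\perp T' .
\]
By \eqref{eq:angles}, the norm of this tensor is at most \((2h+3\sqrt\nu)/\Lambda\). So \(T'-T\) is within \(\delta=2k^2(h+\sqrt\nu)/\Lambda\) of \(\cV\). Apply \eqref{eq:injective} to its projection onto \(\cV\), and \eqref{eq:crude} to the remainder. This gives
\[
 h\le\delta+2\bigl(\Lambda^{-1/2}+n^{k/2}\delta\bigr).
\]
Since \(\Lambda=n^{10k}\), we get \(h\le3\Lambda^{-1/2}\). Thus \(\norm{T'-T}_\infty\le n^{k/2}h\le1/2\).

\emph{A tensor is returned in a gap.} Suppose that no \(T_{(a)}\) has a singular value in \((1/\Lambda,2\Lambda)\). Weyl's inequality shows that the first test is passed. Let \(Q_a\) project onto the left singular vectors of \(T_{(a)}\) with singular values at least \(2\Lambda\). Then \(\norm{Q_a^\perp T}_2\le\sqrt\nu/\Lambda\), and \eqref{eq:angles} gives \(\norm{\widehat P_a^\perp Q_a}_\op\le3/(2\Lambda)\). For \(a\ne b\),
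\[
 \norm{\widehat P_a^\perp\widehat P_b^\perp T}_2
 \le\norm{\widehat P_a^\perp Q_a}_\op\norm{\widehat P_b^\perp T}_2+\norm{Q_a^\perp T}_2
 \le6\sqrt\nu/\Lambda .
\]
The first bound in \eqref{eq:tangent} also holds for \(\widehat\cV\), so \(\dist_2(T,\widehat\cV)\le3k^2\sqrt\nu/\Lambda\). By \eqref{eq:crude}, the least-squares minimum is below \(\Lambda^{-1/2}\).
\end{proof}

\section{Lower bounds from diagonal blocks}\label{app:lower}

We use the tensor form of the block examples for matrix completion \cite{ct,chen}. Let \(\mu\ge1\), and suppose that \(s=n/(\mu r)\ge2\) is an integer. Choose disjoint sets \(I_1,\ldots,I_r\subset[n]\) of size \(s\). Let \(T\) equal \(s^{-k/2}\) on each cube \(I_l^k\) and zero elsewhere. Each \(U_a\) is spanned by the indicators of these sets, so \(T\) has multilinear rank \(r\) and is \(\mu\)-incoherent. The same is true of
\[
 T^\sigma(e)=T(e)\prod_{a=1}^k\sigma_a(e_a)
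\]
for any signs \(\sigma_a(i)\). Note that \(s^{-k/2}=(\mu r/n)^{k/2}\).

\begin{theorem}\label{thm:lower}
For these tensors the following statements hold.
\begin{enumerate}
\item[(a)] Let \(p\le\frac14(\mu r/n)^{k/2}\). With probability at least \(1-r\exp(-s^{k/2}/4)\), there is no convex function \(g\), invariant under orthogonal changes of basis in each mode, for which \(T\) is the unique minimizer of \(g\) among the tensors agreeing with \(T\) on \(\Omega\).
\item[(b)] Let \(D\ge1\) and \(p\le\frac16D^{1-k/2}(\mu r/n)^{k/2}\). Fix \(e_0\in I_1^k\) and draw the signs independently and uniformly. With probability at least \(1-s^{-k/2}\) over \(\Omega\), every polynomial of degree at most \(D\) in the observed values of \(T^\sigma\) is uncorrelated with \(T^\sigma(e_0)\). The coefficients may depend on \(\Omega\) in any way.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) The expected number of observations in a cube is at most \(s^{k/2}/4\). By the Chernoff bound, every cube has at most \(s^{k/2}\) observations with the stated probability. Let \(T_\Omega\) agree with \(T\) on \(\Omega\) and vanish elsewhere. On this event \(T_\Omega\ne T\), and the absolute values of its entries sum to at most one on each cube.

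The restriction of \(T_\Omega\) to \(I_l^k\) is therefore the mean of a random tensor with a single nonzero entry, equal to \(\pm1\) and located in \(I_l^k\). Add these random tensors over \(l\). Every outcome is a sum of \(r\) rank-one tensors whose factors are Euclidean orthonormal in each mode. The same holds for \(T\), so every outcome lies in the orbit of \(T\). Jensen's inequality gives \(g(T_\Omega)\le g(T)\).

(b) The square of each entry is constant, so it suffices to consider products of distinct observed entries. Such a product can be correlated with \(T^\sigma(e_0)\) only if its entries in \(I_1^k\), together with \(e_0\), use every index of every mode an even number of times. The number \(t\le D\) of these entries is then odd.

In one mode, an ordered list with this property is specified by a perfect matching of the \(t+1\) positions and by an index for each matched pair not containing \(e_0\). There are at most \(t^{t/2}s^{(t-1)/2}\) choices. Since \(t!\ge(t/\mathrm e)^t\), the expected number of such observed sets is at most
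\[
 \sum_{t=1}^D\frac{p^t\,t^{kt/2}s^{k(t-1)/2}}{t!}
 \le s^{-k/2}\sum_{t=1}^D\bigl(\mathrm e\,t^{k/2-1}ps^{k/2}\bigr)^t
 \le s^{-k/2}\sum_{t\ge1}2^{-t}.
\]
Markov's inequality completes the proof.
\end{proof}

\paragraph{Scope of the lower bounds.}
Part (a) covers the tensor nuclear norm, sums of nuclear norms of unfoldings, and every other orthogonally invariant convex relaxation, tractable or not. For \(\mu r\le n^c\), none of them improves on the worst-case sample count of Theorem~\ref{thm:main} by more than a constant factor. Part (b) is the usual count of even covers \cite{fko}, stated for low-degree estimation in the sense of \cite{sw}. It is evidence for a computational barrier and not a proof of one. Special families can admit algebraic shortcuts, and the signs in this very example can be attacked by linear algebra over \(\mathbb F_2\).

\end{document}
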